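\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{Random $k$CNF formulas elude semidefinite programming\\ with Gaussian elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known polynomial time algorithms for refuting a random 3CNF formula on $n$ variables need about $n^{3/2}$ clauses. Feige, Kim and Ofek showed that short witnesses of unsatisfiability exist already at about $n^{7/5}$ clauses. Their witnesses combine an eigenvalue bound with linear algebra modulo~2. We study a proof system that contains both tools: sum of squares reasoning of degree $n^{\delta}$, together with case analysis over arbitrary systems of parity equations. We show that $7/5$ is the exact threshold exponent for this system. With $n^{7/5-\e}$ clauses, every refutation needs coefficients of total weight more than $2^{n^{\delta}}$, where $\delta=\delta(\e)>0$. For $k$CNF formulas we determine the threshold exponent for every $k\ge3$. It equals $\frac{k-1}{2}+\frac{2}{k+2}$, which matches the witnesses of Guruswami, Kothari and Manohar.
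\end{abstract}

\section{Introduction}

Fix $k\geq 3$. A random $k$CNF formula $\phi$ on $n$ variables consists of $m$ independent clauses. Each clause has $k$ distinct random variables, in random order and with random signs. Once $m/n$ exceeds a suitable constant, $\phi$ is unsatisfiable with high probability (w.h.p.). The refutation problem asks for a proof of this fact for the formula at hand.

There are two versions of the problem. One may want to find the proof in polynomial time. For $k=3$ this can be done when $m\geq cn^{3/2}$ \cite{FO04}, and Feige and Ofek \cite{FO06} showed that the Lov\'asz $\vartheta$ function fails below $n^{3/2-o(1)}$. Or one may only want a short proof to exist. Here Feige, Kim and Ofek \cite{FKO} reached $m=cn^{7/5}$, by the following argument. Associate with each clause the \emph{parity equation} stating that an odd number of its literals are true.

\begin{enumerate}
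\item An eigenvalue computation shows that a satisfying assignment violates at most about $\sqrt{mn}$ of the parity equations.
\item The parity equations contain many small inconsistent subsystems. A list of these shows that every assignment violates at least about $(m/n)^3$ equations.
\item The two bounds contradict each other when $m\gg n^{7/5}$.
\end{enumerate}

No polynomial size witnesses are known for any smaller exponent. Yet the argument uses its two tools in a very limited way. The semidefinite part has degree two, the parity equations are used only through the list in step~2, and the two parts meet only in the last line. Could a more thorough mixture do better, perhaps even at linear density?

The standard lower bounds for semidefinite programs do not answer this. Like the one in \cite{FO06}, they construct a solution that pretends to satisfy all the parity equations, and Gaussian elimination exposes such a solution at once.

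In this paper we consider certificates in which the two tools are mixed. A certificate may restrict attention to the solutions of any system of linear equations modulo~2, use there the fact that the square of a low degree polynomial is nonnegative, and add up the inequalities obtained. The equations may be of any length, and may depend on $\phi$ in an arbitrary way.

Our main result is that such certificates cannot improve on the exponent $7/5$, even with degree $n^{\delta}$ and total coefficient weight $2^{n^\delta}$. We prove the corresponding tight result for every $k$.

\subsection{Related work}

Feige \cite{Feige02} showed that hardness of refuting random 3CNF formulas implies hardness of approximation for several problems. The lower bound for the $\vartheta$ function \cite{FO06} is subsumed by the sum of squares lower bounds of Grigoriev \cite{Grigoriev} and Schoenebeck \cite{Schoenebeck}, which give degree $n^{\Omega(1)}$ for $n^{k/2-\e}$ clauses. Kothari, Mori, O'Donnell and Witmer \cite{KMOW} extended these to general predicates.

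The witnesses of \cite{FKO} were formalized in $\mathrm{TC}^0$-Frege by M\"uller and Tzameret \cite{MT}. Guruswami, Kothari and Manohar \cite{GKM} extended them to all $k$, with the exponent
\[
\alpha_k=\frac k2-\frac{k-2}{2(k+2)}=\frac{k-1}{2}+\frac{2}{k+2}.
\]

Several lower bounds are known for systems that can use long parities. Braun \cite{Braun} proved an exponential lower bound for resolution over parities; see also Pang \cite{Pang}. That system has no semidefinite part. The work closest to ours is that of Sokolov \cite{Sokolov}, who proved exponential size lower bounds for sum of squares over $\pm1$ variables, for random 11CNF formulas of linear density. His system allows squares of any degree and unbounded coefficients, so his result and ours are incomparable. We know of no published lower bound that matches the exponent $\alpha_k$ in a system that attains it.

Our proof builds on several existing ideas. The functional that we construct is a variant of pseudo-calibration \cite{BHKKMP}, placed on top of the functional of \cite{Grigoriev,Schoenebeck}. We prove its positivity by averaging a hypothetical violation and factoring the average into polynomials of nearly low degree. This plan comes from Lee, Raghavendra and Steurer \cite{LRS} and Hopkins et al.\ \cite{HKPRSS}; see also Kothari and Lin \cite{KL}. The factorization that we need is proved below (Lemma~\ref{lem:factor}). Approximately valid functionals were used against proofs with bounded coefficients in \cite{dRPR}.

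\section{Results}

Variables and literals take values in $\{\pm1\}$, with $+1$ standing for false. The sum of two sets is their symmetric difference. We write $x^T=\prod_{i\in T}x_i$, and use the same notation for other products. For a real function $f$ on $\{\pm1\}^n$, the norms $\|f\|_1$ and $\|f\|_2$ are those of its vector of coefficients in the basis of monomials $x^T$. Note that $\|fg\|_1\le\|f\|_1\|g\|_1$. An \emph{affine subspace} is the solution set of a system of equations of the form $x^T=\pm1$. For a clause $C$ with literals $l_1,\dots,l_k$, the function $\bot_C=\prod_j(1+l_j)/2$ indicates that $C$ is false.

\begin{definition}
A \emph{parity certificate} for $\phi$ is an identity of functions on $\{\pm1\}^n$,
\begin{equation}\label{eq:cert}
-1=\sum_i \one_{V_i}\,q_i^2+\sum_{C\in\phi}p_C\,\bot_C ,
\end{equation}
where the $V_i$ are affine subspaces and the $q_i$ and $p_C$ are real polynomials. Its \emph{degree} is $\max_i\deg q_i$. Its \emph{weight} is $\sum_i\|q_i\|_1^2+\sum_C\|p_C\|_1$.
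\end{definition}

Clearly a formula with such a certificate is unsatisfiable. We place no bound on the number of terms, on the codimensions of the $V_i$, or on the degrees of the $p_C$. When every $V_i$ is the whole cube, \eqref{eq:cert} is a sum of squares refutation. A parity decision tree with sum of squares refutations at its leaves is another special case. An identity between explicit linear combinations of indicators of affine subspaces can be checked in polynomial time, because the mean square of the difference of its two sides can be computed by Gaussian elimination.

\begin{thm}\label{thm:main}
For every $k\geq3$ and $\e>0$ there is $\delta>0$ such that the following holds. W.h.p., a random $k$CNF formula with $m\le n^{\alpha_k-\e}$ clauses has no parity certificate of degree at most $n^\delta$ and weight at most $2^{n^\delta}$.
\end{thm}

The exponent cannot be increased, because the witnesses of \cite{FKO,GKM} can be written as parity certificates.

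\begin{prop}\label{prop:upper}
For every $k\ge3$ and $\e>0$, w.h.p.\ a random $k$CNF formula with $m\geq n^{\alpha_k+\e}$ clauses has a parity certificate of degree at most $k$, with polynomially many terms and polynomial weight.
\end{prop}

\begin{corollary}
A random 3CNF formula with $n^{\beta}$ clauses w.h.p.\ has a parity certificate of constant degree and polynomial weight if $\beta>7/5$, and w.h.p.\ has none if $\beta<7/5$.
\end{corollary}

Theorem~\ref{thm:main} concerns one proof system, and does not exclude witnesses of other kinds. We do not know whether the bound on the degree can be removed, or whether weight can be replaced by the number of terms.

A certificate for a subformula is a certificate for the formula. So in proving the theorem we may assume that $\e<1/(2k+4)$ and $m=n^{\alpha_k-\e}$. We ignore rounding, assume that $n$ is large, and let implied constants depend on $k$ and $\e$. Set
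\begin{gather*}
\eta=n^{-1/(k+2)},\qquad \tau=1-\eta,\qquad D=n^{\e/k}/\eta,\\
L=n^{\e/(10k)},\qquad K=n^{\e^2/(10k)},\qquad G=K^{3/4},\qquad \lambda=K^{1/3}.
\end{gather*}
Each of $\lambda^2,G,K,L,\eta D$ is smaller than the next by a power of $n$. The exponent $\alpha_k$ enters through the two relations
\begin{equation}\label{eq:params}
\frac{m}{n^{k/2}}\,D^{k/2-1}\le n^{-\e/2},\qquad\qquad \eta^2\,\frac{m}{n^{(k-1)/2}}=n^{-\e}.
\end{equation}

We will imitate a distribution that satisfies every clause, but violates each parity equation with probability about $\eta/2$. The first relation in \eqref{eq:params} implies that inconsistent subsystems have more than $D\gg1/\eta$ equations, so this noise hides them. The second says that the noise is too weak for an eigenvalue bound to exclude it. Under such a distribution, a monomial should be biased only if it is a product of few variables and of not many more than $1/\eta$ parity equations.

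For a set $U$ of clauses, let $\partial U$ be the set of variables that occur in an odd number of them. The \emph{length} of a set $T$ of variables, or of the monomial $x^T$, is
\[
\len(T)=\min\{\,|T_0|+\eta|U_0| \;:\; T=T_0+\partial U_0\,\}.
\]
Length is subadditive, and $\len(T)\le|T|\le(k/\eta)\len(T)$.

\begin{definition}\label{def:pe}
A \emph{decaying pseudo-expectation} for $\phi$ is a linear functional $\pE$ on all real functions on $\{\pm1\}^n$ with the following properties.
\begin{enumerate}
\item $1/2\le\pE[1]\le2$, and $|\pE[\bot_C]|\le2^{-G}$ for every clause $C$.
\item $\pE[f^2]\geq-2^{-G}\|f\|_1^2$ whenever all monomials of $f$ have length at most $G$.
\item $|\pE[x^T]|=O(e^{-\len(T)/200})$ for every $T$.
\end{enumerate}
\end{definition}

The next two lemmas give Theorem~\ref{thm:main}, with $\delta=\e^2/(40k)$.

\begin{lemma}\label{lem:reduction}
If $\phi$ has a decaying pseudo-expectation, then every parity certificate for $\phi$ of degree at most $\lambda$ has weight $\Omega(4^\lambda)$.
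\end{lemma}

\begin{lemma}\label{lem:exists}
W.h.p.\ the random formula $\phi$ has a decaying pseudo-expectation.
\end{lemma}

\section{Formulation of the pseudo-expectation}\label{sec:form}

Call the first variable of a clause its \emph{head}, and the set of its other variables its \emph{tail}. For a set $A$ of clauses, $\partial'A$ is the sum of their tails. A \emph{representation} of a set $T$ of variables is a pair $(A,U)$ of disjoint sets of clauses with
\[
T=\partial'A+\partial U,\qquad |U|\le D/4 .
\]
Its \emph{order} is $|A|$. It \emph{avoids} a set $B$ of clauses if $A$ and $U$ are disjoint from $B$. For a set $X$ of variables, let $\cl(X)$ be the union of all sets $U$ of at most $D/2$ clauses with $|\partial U\setminus X|\le1$. Put $R=Ln^{-\e}/\eta$.

\begin{lemma}\label{lem:graph}
W.h.p.\ the following properties hold. They do not depend on the signs in $\phi$.
\begin{enumerate}
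\item[(a)] Every set $U$ of at most $D$ clauses contains at least $(k/2+\e/4)|U|$ variables, and $|\partial U|\geq\e|U|/2$.
\item[(b)] If $|X|\le kR$ then $|\cl(X)|=O(R)$.
\item[(c)] If $|T|\le L$ and $t\le L$, then $T$ has at most $(n^{-4\e/5}/\eta^2)^t$ representations of order $t$.
\end{enumerate}
\end{lemma}

From now on we assume these properties. By (a), a representation of $T$ is determined by $A$, and satisfies $|U|=O(|T|+|A|)$.

For a clause $C$ with literals $l_1,\dots,l_k$ put
\[
y_C=-l_1l_2\cdots l_k,\qquad z_C=-l_2\cdots l_k,\qquad e_C=(1-y_C)/2 .
\]
The parity equation of $C$ is $y_C=1$, and $e_C$ indicates its violation. Either of the equations $y_C=1$ and $z_C=1$ implies $C$. Both $y_C$ and $z_C$ are signed monomials. We denote their signs by $b_C$ and $s_C$. All these signs are independent and uniform.

The function $1+\tau y_C+\eta z_C$ is nonnegative and vanishes when $C$ is false. We would like to use the product of these functions as a density. The product is identically zero, so we truncate its expansion. A formal variable $\zeta$ keeps track of the truncation. We work in the ring $\mathbb R[\zeta]/(\zeta^{K+1})$, with the submultiplicative norm $\|\cdot\|$ given by the sum of the absolute values of the coefficients. For a set $B$ of clauses define
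\[
\Phi_B(x^T)=\sum_{(A,U)}(\eta\zeta)^{|A|}\,\tau^{|U|}\,s^Ab^U ,
\]
where the sum is over the representations of $T$ of order at most $K$ that avoid $B$. Extend $\Phi_B$ linearly over the ring. Write $\Phi=\Phi_\emptyset$, and let $\Psi(f)$ be the sum of the $K+1$ coefficients of $\Phi(f)$. The pseudo-expectation will be an average of functionals of the form $\Psi$.

Let $w_C=1+\tau y_C+\eta\zeta z_C$. If $C\notin B$ and $\deg f\le\e D/10$, then
\begin{equation}\label{eq:absorb}
\Phi_B(f)=\Phi_{B\cup\{C\}}(f\,w_C).
\end{equation}
To see this, sort the representations according to whether $C$ is unused, lies in $U$, or lies in $A$. The cutoff $|U|\le D/4$ causes no discrepancy: by (a), a set $U$ just beyond it has $|\partial U|\geq\e D/8>\deg f+kK$. In all our uses of \eqref{eq:absorb} the degree is $O(K/\eta)=o(D)$.

We need three facts about these functionals. The first two hold w.h.p.\ over the signs $s$, for every choice of $b$.

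\begin{lemma}\label{lem:moments}
W.h.p., for all $|B|\le L$, $|T|\le L$ and $0\le t\le K$, the coefficient of $\zeta^t$ in $\Phi_B(x^T)$ is at most $n^{-\e t/3}$ in absolute value.
\end{lemma}

\begin{lemma}\label{lem:positive}
W.h.p., $\Psi(p^2)\geq-2^{-K}\|p\|_2^2$ for every polynomial $p$ of degree at most $d=201kG$.
\end{lemma}

\begin{lemma}\label{lem:decay}
Assume the conclusion of Lemma~\ref{lem:moments}. Let $|T|\le K/\eta$, and let $T=T_0+\partial U_0$ attain the minimum in $\len(T)$. Let $h$ be the number of distinct heads in $U_0$. Then either $\Phi(x^T)=0$, or $|U_0|=O(K/\eta)$ and
\[
\|\Phi(x^T)\|\le 2^{1-|T_0|}e^{7\eta|U_0|},\qquad\qquad \|\Phi(x^T)\|=O(\tau^h).
\]
\end{lemma}

Lemma~\ref{lem:decay} holds for all $T$ simultaneously. This is what allows the parities in a certificate to depend on the signs of $\phi$.

\section{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
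We apply $\pE$ to \eqref{eq:cert}. The left side becomes at most $-1/2$. So it suffices to show that
\begin{equation}\label{eq:goal}
|\pE[x^T\bot_C]|=O(4^{-\lambda}),\qquad\qquad \pE[\one_Vq^2]\geq-O(4^{-\lambda})\|q\|_1^2
\end{equation}
for all $T$ and $C$, all affine subspaces $V$, and all $q$ of degree at most $\lambda$.

Call $T$ \emph{short} if $\len(T)\le300\lambda$. If $T$ is not short and $\deg f\le2\lambda$, then property~3 of Definition~\ref{def:pe} gives
\begin{equation}\label{eq:long}
|\pE[x^Tf]|=O(e^{-298\lambda/200})\|f\|_1=O(4^{-\lambda})\|f\|_1 .
\end{equation}
This proves the first bound in \eqref{eq:goal} when $T$ is not short. When $T$ is short, apply property~2 to $2^{-\lambda}x^T\pm2^{\lambda}\bot_C$. With property~1 this gives $2|\pE[x^T\bot_C]|\le2\cdot4^{-\lambda}+5\cdot4^{\lambda}2^{-G}$, as required.

For the second bound we may assume that $V$ is nonempty. Then $\one_V=|H|^{-1}\sum_{T\in H}\sigma(T)x^T$, where $H$ is a group of sets and $\sigma$ is a character of $H$. Let $P$ be the set of short elements of $H$. If $|P|\le4^{-\lambda}|H|$ we are done, by \eqref{eq:long} and because $\pE$ is $O(1)$ on every monomial.

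Otherwise let $H'$ be the subgroup generated by $P$. Write an element of $H'$ as a sum of $j$ elements of $P$, with $j$ minimal. Form $\lfloor j/3\rfloor$ disjoint triples of these summands, and consider the $2^{\lfloor j/3\rfloor}$ sums of collections of triples. The translates of $P$ by these sums are disjoint, since otherwise three or more of the summands could be replaced by two. Hence $2^{\lfloor j/3\rfloor}\le4^\lambda$, and $j\le6\lambda+2$. So all elements of $H'$ have length $O(\lambda^2)=o(G)$.

The function $g=|H'|^{-1}\sum_{T\in H'}\sigma(T)x^T$ satisfies $g^2=g$ and $\|g\|_1=1$. By property~2, $\pE[gq^2]=\pE[(gq)^2]\geq-2^{-G}\|q\|_1^2$. The difference $\one_V-(|H'|/|H|)g$ has norm at most one and has no short monomials, so \eqref{eq:long} bounds its contribution.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exists}]
Assume the conclusions of Lemmas~\ref{lem:graph}--\ref{lem:positive}. We first check that $\Psi$ has properties~1 and~2.

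By Lemma~\ref{lem:moments}, $\Psi(1)=1+o(1)$. When $C$ is false we have $w_C=\eta(1-\zeta)$. So \eqref{eq:absorb} gives $\Phi(\bot_C)=\eta(1-\zeta)\Phi_{\{C\}}(\bot_C)$. The sum of the coefficients telescopes to $\eta$ times the coefficient of $\zeta^K$ in $\Phi_{\{C\}}(\bot_C)$. Hence $|\Psi(\bot_C)|\le n^{-\e K/3}$, and property~1 holds.

For property~2 we approximate monomials of small length by polynomials of small degree. We claim that
\begin{equation}\label{eq:errors}
|\Psi(x^Se^B)|\le2(4\eta)^{|B|}\qquad\text{if } |S|\le2G \text{ and } |B|\le2G/\eta ,
\end{equation}
where $e^B=\prod_{C\in B}e_C$. Indeed, $e_Cw_C=\eta e_C(1+\zeta z_C)$. So by \eqref{eq:absorb} the left side is at most $(2\eta)^{|B|}$ times the maximum of $\|\Phi_B(x^T)\|$ over $|T|\le2G+k|B|$. If $|B|\le L/(2k)$, this maximum is at most $2$ by Lemma~\ref{lem:moments}. Otherwise it is at most the number of choices of $A$, which is at most $(m+1)^K\le2^{|B|}$.

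Let $T=T_0+\partial U$ with $|T_0|+\eta|U|\le G$. Then
\[
x^T=b^Ux^{T_0}y^U=b^Ux^{T_0}\sum_{B\subseteq U}(-2)^{|B|}e^B .
\]
Let $p_T$ be the part of this sum with $|B|\le200G$. It has degree at most $d$, and $\|p_T\|_1=n^{O(G)}$. Take another such set $T'=T_0'+\partial U'$. Group the terms of $x^Tx^{T'}-p_Tp_{T'}$ by the union $B$ of their two index sets. The terms with a given union have total absolute coefficient at most $8^{|B|}$. By \eqref{eq:errors},
\[
|\Psi(x^Tx^{T'}-p_Tp_{T'})|\le\sum_{\substack{B\subseteq U\cup U'\\|B|>200G}}2(32\eta)^{|B|}
\le2^{1-200G}(1+64\eta)^{2G/\eta}\le2^{1-15G}.
\]
Now let $f=\sum_Tf_Tx^T$ be as in property~2, and apply Lemma~\ref{lem:positive} to $\sum_Tf_Tp_T$. We get
\[
\Psi(f^2)\geq-\big(2^{1-15G}+2^{-K}n^{O(G)}\big)\|f\|_1^2\geq-2^{-G}\|f\|_1^2 .
\]

To obtain property~3 we average over the choice of heads. Reordering the literals of each clause at random does not change the distribution of $\phi$, the functions $\bot_C$, or the lengths. So w.h.p.\ at least half of the reorderings of $\phi$ satisfy the conclusions of Lemmas~\ref{lem:graph}--\ref{lem:positive}. For $|T|\le K/\eta$ let $\pE[x^T]$ be the average of $\Psi(x^T)$ over these reorderings. For larger $T$ let $\pE[x^T]=0$. Properties~1 and~2 are inherited, since they involve only monomials of degree $O(G/\eta)$.

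Suppose that $\pE[x^T]\neq0$. Fix $T_0$ and $U_0$ as in Lemma~\ref{lem:decay}, and put $\xi=\eta|U_0|$. By (a), $U_0$ contains at least $k|U_0|/2$ variables. Under a random reordering each of them is a head in $U_0$ with probability at least $1/k$, so $\E h\geq|U_0|/2$. Reordering one clause changes $h$ by at most one. By the bounded differences inequality, $h\geq|U_0|/4$ except with probability $e^{-|U_0|/8}$. Therefore Lemma~\ref{lem:decay} gives both
\[
|\pE[x^T]|\le2^{1-|T_0|}e^{7\xi}\qquad\text{and}\qquad|\pE[x^T]|=O(e^{-\xi/8}).
\]
Their geometric mean with weights $0.01$ and $0.99$ is $O(e^{-(|T_0|+\xi)/200})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
For $t=0$ the coefficient has at most one term. For $t\geq1$ it is a polynomial of degree $t$ in $s$, in which distinct representations give distinct monomials. By (c) its second moment is at most $n^{-4\e t/5}$. The hypercontractive inequality \cite{ODonnell} states that $(\E|f|^q)^{1/q}\le q^{t/2}(\E f^2)^{1/2}$ for $f$ of degree $t$ and $q\ge2$. With $q=L^2$, it shows that the coefficient exceeds $2L^tn^{-2\e t/5}$ in absolute value with probability at most $2^{-L^2}$. This threshold is less than $n^{-\e t/3}$, and there are only $n^{O(L)}$ choices of $(B,T,t)$.
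\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
The idea is to drop the parity equations of a random set $E$ of clauses, and to satisfy these clauses instead by substituting for $s_C$ the monomial of the tail of $C$. A violating polynomial depends on $s$, but its dependence on the few signs in $E$ is weak enough to permit this substitution.

Let $N=n^{O(d)}=n^{o(K)}$ be the number of monomials of degree at most $d$. For each $s$, let $p_s$ minimize $\Psi(p^2)$ over polynomials of degree at most $d$ with $\|p\|_2\le1$. The minimum is never positive. So by Markov's inequality it suffices to prove
\begin{equation}\label{eq:avg}
\E_s\Psi(p_s^2)\geq-n^{-\Omega(K)} .
\end{equation}
Expand $p_s(x)^2=\sum_{A,T}F_{A,T}\,s^Ax^T$. Here $|T|\le2d$, and $\sum F_{A,T}^2=\E_{s,x}\,p_s(x)^4\le N$.

\medskip\noindent\emph{Dropping equations.}
Let $E$ contain each clause independently with probability $\eta$. Define $\Lambda_E(x^T)=b^U$ if $T=\partial U$ for a set $U$ of at most $D/4$ clauses outside $E$, and $\Lambda_E(x^T)=0$ if there is no such set. This is the functional of \cite{Grigoriev,Schoenebeck}. It is nonnegative on squares of polynomials of degree at most $L$. Indeed, for $|T|,|T'|\le L$, a set $U$ that witnesses $\Lambda_E(x^{T+T'})\ne0$ has size $O(L)$, by (a). So this relation between $T$ and $T'$ is transitive, and on each of its classes the matrix $\Lambda_E(x^{T+T'})$ has the form $vv^{\mathsf T}$.

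Put $c_E(A,T)=\one_{A\subseteq E}\,\Lambda_E(x^{T+\partial'A})$. Disjoint sets $A$ and $U$ satisfy $A\subseteq E$ and $U\cap E=\emptyset$ with probability $\eta^{|A|}\tau^{|U|}$. Hence $\Psi(x^T)=\sum_{|A|\le K}s^A\,\E_Ec_E(A,T)$, and
\[
\E_s\Psi(p_s^2)=\E_EZ_E,\qquad\text{where}\quad Z_E=\sum_{|A|\le K,\ T}F_{A,T}\,c_E(A,T).
\]
Let $r_t(E)$ be the sum of $c_E(A,T)^2$ over $|A|=t$ and $|T|\le2d$. By (c), $\E_Er_t\le N^2\rho^t$, where $\rho=n^{-4\e/5}/\eta\geq1$. Put $\Gamma=n^{\e K/10}$. Call $E$ \emph{good} if $r_t(E)\le\Gamma N^2\rho^t$ for all $t\le K$. The probability $\beta$ that $E$ is not good is at most $(K+1)/\Gamma$.

The probability that $E$ is not good and contains a given $t$-set is at most $\min(\beta,\eta^t)\le\beta^{\e}\eta^{(1-\e)t}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bad}
\E_E\big[\one_{E\text{ not good}}\,|Z_E|\big]\le\sum_{t\le K}\big(N\beta^{\e}\eta^{(1-\e)t}\big)^{1/2}\big(N^2\rho^t\big)^{1/2}=n^{-\Omega(K)},
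\end{equation}
because $\eta^{1-\e}\rho\le n^{-3\e/5}$.

\medskip\noindent\emph{Factoring.}
Apply Lemma~\ref{lem:factor} below to $M(s)=p_sp_s^{\mathsf T}$, viewing $p_s$ as its vector of coefficients. For each $E$ we get vectors $Q_{A,T}$, indexed by $A\subseteq E$ and $|T|\le d$, such that
\[
\sum_{A\subseteq E,\ T}F_{A,T}\,s^Ax^T=\Big\|\sum_{A,T}Q_{A,T}\,s^Ax^T\Big\|^2 .
\]
Moreover $S_E=\sum_{A,T}W^{|A|}\|Q_{A,T}\|^2$ has expectation at most $3N$, where $W=1/(8\eta\log_2m)$. Comparing coefficients gives
\begin{equation}\label{eq:Z}
Z_E=\sum_{\substack{A_1,T_1,A_2,T_2\\|A_1+A_2|\le K}}\langle Q_{A_1,T_1},Q_{A_2,T_2}\rangle\;c_E(A_1+A_2,T_1+T_2).
\end{equation}
The terms with $|A_1|,|A_2|\le K/2$ add up to
\[
\Lambda_E\Big(\Big\|\sum_{|A|\le K/2,\ T}Q_{A,T}\,x^{T+\partial'A}\Big\|^2\Big),
\]
which is nonnegative since $d+kK\le L$.

\medskip\noindent\emph{The remaining terms.}
Let $E$ be good. Fix $a_1=|A_1|$, $a_2=|A_2|$ and $t=|A_1+A_2|\le K$. Note that $t\le a_1+a_2$. For a set $J$ let $\mu_i(J)$ be the sum of $\|Q_{A,T}\|^2$ over all $T$ and all $A\supseteq J$ of size $a_i$. Then $\sum_J\mu_i(J)\le(2/W)^{a_i}S_E$.

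Among the terms with $A_1\cap A_2=J$, each value of $(A_1+A_2,T_1+T_2)$ occurs at most $2^tN$ times. By Cauchy--Schwarz, these terms contribute at most $(2^tNr_t\,\mu_1(J)\mu_2(J))^{1/2}$ in absolute value. Summing over $J$, with Cauchy--Schwarz again, gives at most
\[
\sqrt\Gamma\,N^2\,(4\rho/W)^{(a_1+a_2)/2}\,S_E\le\sqrt\Gamma\,N^2\,n^{-\e(a_1+a_2)/3}\,S_E .
\]
All remaining terms of \eqref{eq:Z} have $a_1+a_2>K/2$. So $Z_E\geq-\sqrt\Gamma N^2n^{-\e K/7}S_E$ for good $E$. Since $\sqrt\Gamma=n^{\e K/20}$ and $\E S_E\le3N$, this and \eqref{eq:bad} prove \eqref{eq:avg}.
\end{proof}

\begin{lemma}\label{lem:factor}
For each $s\in\{\pm1\}^m$ let $M(s)$ be a positive semidefinite $N\times N$ matrix of trace at most one. Let $E\subseteq[m]$ contain each element independently with probability $\eta$, and let $M_E(s)$ be the average of $M$ over the coordinates outside $E$. Suppose that $m\ge2$, and that $W=1/(8\eta\log_2m)$ satisfies $1\le2W\le m$. Then for each $E$ there are vectors $Q_{A,i}$, indexed by $A\subseteq E$ and $i\in[N]$, such that
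\[
M_E(s)_{ij}=\Big\langle\sum_As^AQ_{A,i},\ \sum_As^AQ_{A,j}\Big\rangle
\qquad\text{and}\qquad
\E_E\sum_{A,i}W^{|A|}\|Q_{A,i}\|^2\le3N .
\]
\end{lemma}

\begin{proof}
Put $w=2W$ and $r=1+1/\log_2m$. Then $r\le2$, $w^{r-1}\le2$ and $4\eta w=r-1$.

We first prove an inequality for one coordinate. Let $M_+$ and $M_-$ be positive semidefinite, and let $Y$ be their average. Put $P_0=(\sqrt{M_+}+\sqrt{M_-})/2$ and $P_1=(\sqrt{M_+}-\sqrt{M_-})/2$. Then $(P_0\pm P_1)^2=M_\pm$ and $P_0^2+P_1^2=Y$. We claim that
\begin{equation}\label{eq:step}
(1-\eta)\tr Y^r+\eta\tr(P_0^2+wP_1^2)^r\le\tfrac12\tr M_+^r+\tfrac12\tr M_-^r .
\end{equation}

The matrix $Y'=P_0^2+wP_1^2=Y+(w-1)P_1^2$ satisfies $Y'\preceq wY$. The function $\tr(\cdot)^r$ is convex and $u\mapsto u^{r-1}$ is operator monotone. Hence
\begin{equation}\label{eq:cost}
\eta\big(\tr Y'^r-\tr Y^r\big)\le\eta rw\tr(Y'^{\,r-1}P_1^2)\le(r-1)\tr(Y^{r-1}P_1^2).
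\end{equation}
For $u\geq0$ we have
\[
u^r-1-r(u-1)\geq(r-1)(u\ln u-u+1)\geq(r-1)(\sqrt u-1)^2,
\]
where the last step uses $\ln u\geq2-2/\sqrt u$. It follows that for every positive semidefinite $Z$,
\begin{equation}\label{eq:gain}
\tr\big(Z^r-Y^r-rY^{r-1}(Z-Y)\big)\geq(r-1)\tr\big(Y^{r-1}(\sqrt Z-\sqrt Y)^2\big).
\end{equation}
Indeed, each side is the sum of the corresponding scalar expression over pairs of eigenvalues of $Z$ and $Y$, weighted by the squared inner product of their eigenvectors. Average \eqref{eq:gain} over $Z=M_\pm$. The linear terms cancel, and $P_1^2\preceq\frac12\sum_\pm(\sqrt{M_\pm}-\sqrt Y)^2$. So
\[
\tfrac12\tr M_+^r+\tfrac12\tr M_-^r-\tr Y^r\geq(r-1)\tr(Y^{r-1}P_1^2).
\]
Together with \eqref{eq:cost}, this proves \eqref{eq:step}.

We now process the coordinates one at a time, starting with $X=M$. After $j$ steps, $X$ is a positive semidefinite matrix that depends on $E\cap[j]$ and on $s_{j+1},\dots,s_m$. It consists of $N\times N$ blocks $X_{A,B}$, for $A,B\subseteq E\cap[j]$. We maintain that
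\[
\sum_{A,B}w^{-(|A|+|B|)/2}s^As^BX_{A,B}
\]
is the average of $M$ over the coordinates in $[j]\setminus E$. To process a coordinate, let $M_\pm$ be the two values that $X$ takes as this coordinate varies. If the coordinate is not in $E$, replace $X$ by $Y$. If it is in $E$, replace $X$ by
\[
\begin{pmatrix}P_0\\ \sqrt w\,P_1\end{pmatrix}\begin{pmatrix}P_0&\sqrt w\,P_1\end{pmatrix},
\]
where the second half is indexed by the sets that contain the new coordinate. The invariant is preserved because $(P_0\pm P_1)^2=M_\pm$. This matrix has the same nonzero eigenvalues as $P_0^2+wP_1^2$. So by \eqref{eq:step}, the expectation of $\tr X^r$ does not increase. At the end, $\E_E\tr X^r\le1$.

Take vectors whose Gram matrix is the final $X$, and obtain $Q_{A,i}$ by scaling them by $w^{-|A|/2}$. The required identity is the invariant. The exponent conjugate to $r$ is $r'=1+\log_2m$. By H\"older's inequality for traces,
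\[
\sum_{A,i}W^{|A|}\|Q_{A,i}\|^2=\sum_A2^{-|A|}\tr X_{A,A}\le(\tr X^r)^{1/r}\big(N(1+2^{-r'})^m\big)^{1/r'}\le3N(\tr X^r)^{1/r}.
\]
Taking expectations completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
If $\Phi(x^T)\ne0$, then $T$ has a representation of order at most $K$, and so $\len(T)=O(K)$. Thus $|T_0|=O(K)$ and $|U_0|=O(K/\eta)$. The set $T$ may be far too large for Lemma~\ref{lem:moments}. We will express $\Phi(x^T)$ through values to which that lemma does apply.

Multiplying out verifies the identity
\begin{equation}\label{eq:four}
y_Cw_C=\underbrace{\tau\,w_C}_{0}\;+\;\underbrace{\eta\zeta\,y_Cz_C\,w_C}_{1}\;-\;\underbrace{2\tau\eta\zeta\,z_C}_{2}\;+\;\underbrace{(1-\tau^2-\eta^2\zeta^2)\,y_C}_{3}.
\end{equation}
Here $y_Cz_C$ is the head literal of $C$. The four coefficients have norms at most $\tau,\eta,2\eta,2\eta$.

By \eqref{eq:absorb}, $\Phi(x^T)=\pm\Phi_{U_0}(x^{T_0}\prod_{C\in U_0}y_Cw_C)$. Expand the product using \eqref{eq:four}, and absorb the remaining factors $w_C$ using \eqref{eq:absorb}. We get one term for each labeling $\omega:U_0\to\{0,1,2,3\}$. Let $n_i$ be the number of clauses labeled $i$, and let $B_\omega$ be the set of clauses labeled 2 or 3. Let $T_\omega$ be the sum of $T_0$, the heads of the clauses labeled 1, the tails of those labeled 2, and the variable sets of those labeled 3. The term of $\omega$ has norm at most
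\[
\pi(\omega)\,\|\Phi_{B_\omega}(x^{T_\omega})\|,\qquad\text{where}\quad\pi(\omega)=\tau^{n_0}\eta^{n_1}(2\eta)^{n_2+n_3}.
\]

Call $\omega$ \emph{live} if $n_1+n_2\le K$ and $T_\omega$ has a representation $(A,U)$ of order at most $K$ that avoids $B_\omega$. All other terms vanish. For live $\omega$, let $\nu(\omega)$ be the least order of such a representation. The disjoint union of $U$ and the clauses labeled 3 has at most $D$ clauses, and its image under $\partial$ has size $O(K)$. By (a), $|U|+n_3=O(K)$. So $|B_\omega|,|T_\omega|\le L$, and Lemma~\ref{lem:moments} gives
\begin{equation}\label{eq:sum}
\|\Phi(x^T)\|\le2\sum_{\omega\text{ live}}\pi(\omega)\,n^{-\e\nu(\omega)/3}.
\end{equation}

\medskip\noindent\emph{The first bound.}
The tail of a clause $C$ is its head plus $\partial\{C\}$. So for live $\omega$ we can write $T_0=T_1+\partial U_1$, with $|T_1|\le n_1+n_2+\nu(\omega)$ and $|U_1|=O(K)$. By the minimality of $(T_0,U_0)$ we have $|T_0|\le|T_1|+\eta|U_1|$. Since $\eta|U_1|<1$, it follows that $|T_0|\le n_1+n_2+\nu(\omega)$. Thus $n^{-\e\nu(\omega)/3}\le2^{n_1+n_2-|T_0|}$, and \eqref{eq:sum} is at most $2^{1-|T_0|}(\tau+8\eta)^{|U_0|}$. This gives the first bound.

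\medskip\noindent\emph{The second bound.}
Choose a set $U'\subseteq U_0$ of $h$ clauses with distinct heads. An \emph{item} is a pair $(C,1)$ with $C\in U'$, or a pair $(C,2)$ or $(C,3)$ with $C\in U_0$. There are $O(K/\eta)$ items. A labeling is determined by the set $J\subseteq U_0\setminus U'$ of clauses outside $U'$ labeled 1, together with the set $I$ of items that it uses. We have
\[
\pi(\omega)\le\tau^h\cdot\eta^{|J|}\tau^{|U_0|-h-|J|}\cdot(3\eta)^{|I|},
\]
and the middle factor sums to one over $J$. Fix $J$, and let $N_{a,t}$ be the number of live labelings with $|I|=a$ and $\nu=t$. It suffices to show that
\begin{equation}\label{eq:items}
\sum_{a,t}(3\eta)^aN_{a,t}\,n^{-\e t/3}=O(1).
\end{equation}

Trivially $N_{a,t}\le O(K/\eta)^a$. We prove below that also
\begin{equation}\label{eq:count}
N_{a,t}\le6\,m^t\,(n^{-\e/2}/\eta)^a .
\end{equation}
Take the geometric mean of these two bounds, with weight $\e/(3k)$ on \eqref{eq:count}. As $m\le n^{k/2}$, this gives
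\[
(3\eta)^aN_{a,t}\le6\,n^{\e t/6}\big(O(K)\,n^{-\e^2/(6k)}\big)^a\le6\,n^{\e t/6}\,2^{-a},
\]
which implies \eqref{eq:items}.

\medskip\noindent\emph{Proof of \eqref{eq:count}.}
Fix one of the at most $m^t$ choices of $A$. Let $\mathcal F$ be the family of sets $I$ counted by $N_{a,t}$ for which $T_\omega$ has a representation $(A,U_I)$ avoiding $B_\omega$. Recall that $a$ and $|U_I|$ are $O(K)$.

Select each item independently with probability $\theta=n^{-\e}$. Say that $I\in\mathcal F$ is \emph{captured} if all its items are selected, at most $R$ items are selected in total, and no item $(C,2)$ or $(C,3)$ with $C\in U_I$ is selected. The items forbidden by the last condition are not in $I$. Given that all of $I$ is selected, the expected number of selected items is $o(R)$, and the expected number of selected forbidden items is $o(1)$. So $I$ is captured with probability at least $\theta^a/2$.

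Next we bound the number of captured sets. Expose the items in a fixed order, stopping if more than $R$ have been selected. At the turn of an item, let $X$ be the set of variables in the clauses of the items selected earlier. An item $(C,2)$ or $(C,3)$ is \emph{critical} if $C\in\cl(X)$. An item $(C,1)$ is critical if the head of $C$ lies in $X$ or in a clause of $\cl(X)$. The set $X$ only grows, and the heads in $U'$ are distinct. So by (b) there are always at most $\Theta=O(R)$ critical items, where we take $\Theta\geq R\geq1/\theta$. Whether an item is critical is decided before it is exposed. Hence the number $Z$ of selected critical items is stochastically dominated by a binomial variable with parameters $\Theta$ and $\theta$.

Let $I\neq I'$ both be captured. We claim that the last item of $I+I'$ is critical. Let $C$ be its clause, and put $U=U_I+U_{I'}$. Adding the two representations shows that $\partial U$ agrees outside $X$ with the head, the tail, or the variable set of $C$, according to whether the label is 1, 2 or 3. For label 1, either the head lies in $X$, or it lies in a clause of $U\subseteq\cl(X)$. For labels 2 and 3 we have $C\notin U$, since both sets are captured. Then $\partial(U\cup\{C\})$ has at most one variable outside $X$, so $C\in\cl(X)$. This proves the claim.

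A captured set is therefore determined by its critical items. Consequently
\[
|\mathcal F|\,\frac{\theta^a}{2}\le\E\sum_{j\le a}\binom Zj\le\sum_{j\le a}\frac{(\Theta\theta)^j}{j!}\le3(\Theta\theta)^a .
\]
Since $\Theta\le n^{-\e/2}/\eta$, this proves \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Write $\gamma(u)=m\,n^{-k/2}u^{k/2-1}$ and $\Delta=m/n^{(k-1)/2}$. By \eqref{eq:params}, $\gamma(u)\le n^{-\e/2}$ for $u\le D$, and $\Delta=n^{-\e}/\eta^2\ge1$.

(a) Let $v=(k/2+\e/4)u$. The probability that some $u$ clauses lie within $v$ variables is at most
\[
\binom mu\binom nv\Big(\frac vn\Big)^{ku}\le\big(O(1)\,\gamma(u)\,n^{\e/4}\big)^u .
\]
The sum over $1\le u\le D$ is $o(1)$. If $u$ clauses contain at least $v$ variables, then at least $2v-ku=\e u/2$ of these occur exactly once.

For the other two parts we use the following estimate. Fix $g$ positions in $\phi$. If every variable occurs an even number of times in them, then the positions can be paired so that paired positions hold the same variable. This has probability at most $(2g/n)^{g/2}$.

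(b) Let $X_0$ be the set of variables $v$ such that $\{v\}=\partial U$ for some $|U|\le D$. Such a set $U$ has $u\geq3$ clauses. Hence
\[
\E|X_0|\le\sum_{u=3}^D\binom mu\,ku\,\Big(\frac{2ku}{n}\Big)^{(ku-1)/2}\le\sqrt n\sum_{u=3}^D\big(O(1)\gamma(u)\big)^u=O\big(\sqrt n\,\gamma(1)^3\big)+o(1).
\]
Now $\sqrt n\,\gamma(1)^3=n^{(4-k)/(k+2)-3\e}\le n^{-3\e}/\eta$. So w.h.p.\ $|X_0|\le R$.

We build $\cl(X)$ by adding its defining sets $U$ one at a time. Let $H$ be the current union, and put $U^*=U\setminus H$. Call a variable of $U^*$ new if it is not in $X\cup X_0$ and not in a clause of $H$. All new variables except possibly one occur an even number of times in $U^*$. So there are at most $(k|U^*|+1)/2$ new variables. Equality would mean that $\partial U^*$ is a single new variable, which would then belong to $X_0$. So there are at most $k|U^*|/2$ of them.

At every stage, then, $H$ contains at most $|X\cup X_0|+k|H|/2$ variables. As long as $|H|\le D$, part (a) gives $|H|\le(4/\e)|X\cup X_0|=O(R)$, which is less than $D/2$. Each step adds at most $D/2$ clauses, so this bound persists to the end.

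(c) First take $T=\emptyset$ and $1\le t\le2L$. By (a) we need only count representations with $u=|U|=O(L)$. Put $g=(k-1)t+ku$. Their expected number is at most
\[
\sum_u\binom mt\binom mu\Big(\frac{2g}{n}\Big)^{g/2}\le\sum_u\big(O(1)\Delta(t+u)^{(k-3)/2}\big)^t\big(O(1)\gamma(t+u)\big)^u\le2\big(L^{k/2}\Delta\big)^t .
\]
Put $\Delta_1=L^k\Delta$. By Markov's inequality, w.h.p.\ the empty set has at most $\Delta_1^t$ representations of order $t$, for all $t\le2L$.

Call a family of $t$-sets of clauses \emph{coherent} if the sum of any two of them is the first component of a representation of $\emptyset$. We show by induction on $t\le L$ that a coherent family $\mathcal A$ has at most $(4\Delta_1)^t$ members. The case $t=0$ is trivial. Consider the ordered pairs $A,A'\in\mathcal A$ with $|A+A'|=2j>0$. There are at most $(2\Delta_1)^{2j}$ choices of $(A\setminus A',A'\setminus A)$. For each choice, the possible intersections form a coherent family of $(t-j)$-sets. So
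\[
|\mathcal A|(|\mathcal A|-1)\le\sum_{j=1}^t(2\Delta_1)^{2j}(4\Delta_1)^{t-j}\le\tfrac13(4\Delta_1)^{2t},
\]
which completes the induction.

Finally let $|T|\le L$ and $1\le t\le L$; for $t=0$ the claim follows from (a). Color each clause red with probability $L^{-2}$, and blue otherwise. A representation $(A,U)$ of $T$ of order $t$ has $|U|=O(L)$. So with probability at least $L^{-2t}/2$, all of $A$ is red and all of $U$ is blue. For any coloring, the first components of the representations colored in this way form a coherent family. Hence $T$ has at most $2(4L^2\Delta_1)^t\le(L^{k+3}\Delta)^t$ representations of order $t$. As $L^{k+3}\le n^{\e/5}$, this proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
This is the argument of \cite{FKO,GKM}, written in the form \eqref{eq:cert}. We may assume that $m=n^{\alpha_k+\e}$ with $\e$ small. Expanding $\bot_C$ gives $2^k\bot_C=2e_C+g_C$, where $g_C$ is the sum of the products of the nonempty proper subsets of the literals of $C$. We use two known results.

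The first is due to Allen, O'Donnell and Witmer \cite{AOW}, and for $k=3$ it is an eigenvalue bound. W.h.p.\ there is $B=\sqrt m\,n^{(k-1)/4}(\log n)^{O(1)}$ such that $B+\sum_Cg_C$ equals on the cube a sum $\sum_iq_i^2$ with $\deg q_i\le k$.\footnote{In \cite{AOW} each possible clause is included independently, and variables may repeat within a clause. Take such a formula with $m/2$ expected clauses. Discarding its $O(m/n)$ clauses with repeated variables increases $B$ by $O(m/n)$, which is negligible. The rest can be coupled to be a subformula of $\phi$ w.h.p., and we work with that subformula.} Averaging over the cube gives $\sum_i\|q_i\|_2^2=B$. Since the degree is bounded, this sum has polynomial weight, and we may take it to have polynomially many terms. Note that $B=\eta m\,n^{-\e/2+o(1)}$.

The second is the hypergraph Moore bound \cite{GKM,HKM}. Every set of $n(n/r)^{k/2-1}(\log n)^{O(1)}$ clauses has a nonempty subset $U$ of size $O(r\log n)$ with $\partial U=\emptyset$. For $r=1/\eta$ the required number of clauses is $n^{\alpha_k+o(1)}$. So we can greedily find $\Omega(\eta m/\log n)$ disjoint sets $U$ of this kind. The constants $y^U=b^U$ are independent random signs. Hence w.h.p.\ the number $N$ of these sets with $y^U=-1$ is larger than $B$.

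Let $C_1,\dots,C_u$ be one of these $N$ sets, and put $P_j=(1-y_{C_1}\cdots y_{C_j})/2$. Then $P_0=0$, $P_u=1$, and $P_j=P_{j-1}+e_{C_j}-2P_{j-1}e_{C_j}$. Therefore
\[
\sum_je_{C_j}-1=2\sum_jP_{j-1}e_{C_j}.
\]
Each $P_{j-1}e_{C_j}$ is the indicator of an affine subspace, and so is each $e_C$. It follows that $\sum_Ce_C-N$ is a nonnegative combination of at most $m$ such indicators. Finally,
\[
-(2N-B)=\Big(B+\sum_Cg_C\Big)+2\Big(\sum_Ce_C-N\Big)-2^k\sum_C\bot_C .
\]
Dividing by $2N-B$ gives the certificate.
\end{proof}

\end{document}
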